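\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
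\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Power-saving bounds in six squares]{Power-saving bounds for translation-invariant equations in six squares}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the system $\sum_{i=1}^3 \lambda_i (x_i^j - y_i^j) = 0$, $j = 1,2$, can be solved in six distinct elements of any subset of $[N]$ of density at least $C N^{-c}$, where $c > 0$ is absolute. Six is the critical number of variables for this system, and the bounds available so far, which come from Szemer\'edi's theorem, are of the form $\exp(-(\log N)^c)$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

How dense can a subset of $[N]$ be if it has no non-trivial solution to a given translation-invariant system? For a single linear equation, two kinds of answer are known. When one coefficient has the opposite sign to all the others, Behrend's construction~\cite{behrend} gives solution-free sets of density $\exp(-C\sqrt{\log N})$. When the coefficients split into two groups with sum zero, the pigeonhole principle saves a power of $N$, as Ruzsa observed~\cite{ruzsa}. In this article we save a power of $N$ for a quadratic system which is out of reach of the pigeonhole principle.

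Let $\lambda_1,\dots,\lambda_s$ be non-zero integers with sum zero, and consider the system
\begin{align}
\label{eq:general}
\begin{split}
\lambda_1 n_1 + \dots + \lambda_s n_s &= 0, \\
\lambda_1 n_1^2 + \dots + \lambda_s n_s^2 &= 0.
\end{split}
\end{align}
A solution is \emph{non-trivial} if its entries are pairwise distinct. Smith~\cite{smith} and Keil~\cite{keil} obtained doubly logarithmic density bounds for~\eqref{eq:general}, for $s \geq 9$ and $s \geq 7$ respectively, and Henriot~\cite{henriot} removed one logarithm.

\begin{theoremintro}[Henriot]
\label{thm:henriot}
Let $s \geq 7$, and suppose that at least two of the $\lambda_i$ are positive and at least two are negative. There is $c > 0$, depending on the coefficients, such that~\eqref{eq:general} has a non-trivial solution in every subset of $[N]$ of density at least $2(\log N)^{-c}$.
\end{theoremintro}

Henriot also raised the question of the true density bound. He suggested a bound of Behrend type for large $s$, and left small $s$ without a prediction. Since every affine image of a solution is a solution, bounds for Szemer\'edi's theorem apply to~\eqref{eq:general}. The work of Leng, Sah and Sawhney~\cite{LSS} and a recent preprint of OpenAI~\cite{openai} have therefore superseded Theorem~\ref{thm:henriot}, the latter with a bound $\exp(-(\log N)^c)$. By Behrend's construction, this route can never save a power of $N$.

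We study the symmetric case of~\eqref{eq:general}, in which $s = 2r$ and the coefficients are $\pm\lambda_1,\dots,\pm\lambda_r$. For $r = 2$, all non-trivial solutions are affine images of one four-point pattern, so Behrend's construction applies. For $r \geq 4$, Cauchy--Schwarz shows that a set of density $\delta$ has $\gg \delta^{2r} N^{2r-3}$ solutions, of which $O(N^{2r-4}\log N)$ are trivial, and a power saving follows. This leaves the system
\begin{align}
\label{eq:system}
\begin{split}
\lambda_1 x_1 + \lambda_2 x_2 + \lambda_3 x_3 &= \lambda_1 y_1 + \lambda_2 y_2 + \lambda_3 y_3, \\
\lambda_1 x_1^2 + \lambda_2 x_2^2 + \lambda_3 x_3^2 &= \lambda_1 y_1^2 + \lambda_2 y_2^2 + \lambda_3 y_3^2,
\end{split}
\end{align}
which for $\lambda_i = 1$ is Vinogradov's quadratic system at its critical exponent. Here Cauchy--Schwarz only provides $\gg \delta^6 N^3$ solutions, fewer than the $\delta^3 N^3$ diagonal ones. The restriction estimate behind Theorem~\ref{thm:henriot} also fails at this exponent. Our main result is that a power saving holds nonetheless.

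\begin{theoremintro}
\label{thm:main}
There is an absolute constant $c > 0$ with the following property. Let $\lambda_1,\lambda_2,\lambda_3$ be non-zero integers, let $C$ be large enough in terms of them, and let $A$ be a subset of $[N]$ of density
\begin{align*}
\delta \geq C N^{-c}.
\end{align*}
Then $A$ contains a non-trivial solution to~\eqref{eq:system}. In fact it contains $\gg \delta^6 N^3 (\log N)^{-2}$ of them.
\end{theoremintro}

The theorem carries over to some other systems. The first of these is a quadratic counterpart of Ruzsa's observation, and the second is the cubic Vinogradov system at its critical exponent.

\begin{corollaryintro}
\label{cor:main}
There is an absolute constant $c > 0$ such that the following holds for every subset $A$ of $[N]$ of density at least $N^{-c}$, once $N$ is large in terms of the coefficients.
\begin{enumerate}
\item If $\lambda_1,\dots,\lambda_s$ can be partitioned into three non-empty groups with sum zero, then~\eqref{eq:general} has a solution in $A$ taking six distinct values, each of which carries a non-zero total coefficient.
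\item There are twelve distinct elements $a_1,\dots,a_6,b_1,\dots,b_6$ of $A$ such that $\sum_i a_i^j = \sum_i b_i^j$ for $j = 1,2,3$.
\end{enumerate}
\end{corollaryintro}

The closest earlier work on a critical problem of this kind is that of Croot, Mao, Pohoata, Sheffer and Yip~\cite{CMPSY}. They save a factor $\exp(-c\log N/\log\log N)$ for Sidon sets of squares and for related questions, by pigeonholing modulo many small primes. For~\eqref{eq:system}, the divisor bound limits any such argument to a saving of $N^{o(1)}$, since each triple $(x_1,x_2,x_3)$ lies in only $N^{o(1)}$ solutions. Lott, Magyar and Ponagandla~\cite{LMP} save a power of $N$ for similar copies of a simplex in $\Z^d$ with $d$ large. In their problem the only obstructions to uniformity are major arcs, whereas for~\eqref{eq:system} every quadratic phase is one.

Our main input is an inverse theorem with polynomial bounds, Theorem~\ref{thm:inverse} below. It states that a suitable count of non-trivial solutions is controlled by correlations with genuine quadratic phases $e(\theta x^2 + \beta x)$. The proof uses Gowers' additive quadruple argument~\cite{gowers:sz}, the dual function technique of Peluse and Prendiville~\cite{PP}, and a concatenation step in the spirit of Tao and Ziegler~\cite{TZ}. It does not use Freiman's theorem, which would cost us the polynomial bounds. We then show that the count is positive on combinations of quadratic phases. This is related to the positivity which Green and Tao exploit for four-term progressions~\cite{GT:r4}. The passage from phases to arbitrary functions uses the Hahn--Banach theorem, as in~\cite{gowers:hb}.

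In the other direction, the system~\eqref{eq:system} has $O(N^3 \log N)$ solutions in $[N]$, by H\"older's inequality and the sixth moment bound in~\cite{bourgain}. Random deletion therefore gives sets of size $N^{3/5 - o(1)}$ with no non-trivial solution. We have not computed our exponent $c$, which is very small, and we do not know the true one.

\section{Notation}
\label{sec:notation}

Exchanging $x_i$ and $y_i$ if necessary, we assume that $\lambda = (\lambda_1,\lambda_2,\lambda_3)$ has positive entries, and we put $\sigma = \lambda_1 + \lambda_2 + \lambda_3$. Implied constants may depend on $\lambda$, but all exponents are absolute. The letter $C$ denotes a large constant which may change from line to line.

We write $\T = \R/\Z$, $e(\xi) = e^{2\pi i \xi}$, and $\|\xi\|$ for the distance from $\xi$ to $\Z$. For a finitely supported $f : \Z \to \C$, we set
\begin{gather*}
\wh{f}(\xi) = \sum_x f(x) e(\xi x), \qquad
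\Delta_h f(x) = f(x+h)\ol{f(x)}, \\
\|f\|_u = \sup_{\theta,\beta \in \R} \Big| \frac{1}{N} \sum_x f(x) e(\theta x^2 + \beta x) \Big|.
\end{gather*}
We call $f$ \emph{bounded} if $|f| \leq 1$ and $f$ is supported in $[-CN,CN]$.

Throughout, we use the parameters
\begin{align*}
H = N^{1/1000}, \qquad U = N/H^2, \qquad K = N^{\kappa},
\end{align*}
where $\kappa > 0$ is any sufficiently small constant and $N$ is large in terms of $\kappa$ and $\lambda$. We write $X \la Y$ or $Y \ga X$ when $|X| \leq K^{C} Y$, for an absolute exponent $C$ which does not depend on $\kappa$. A subset of a finite set is \emph{dense} if its relative size is $\ga 1$. When these notions occur in both the hypothesis and the conclusion of a statement, the exponents in the conclusion depend only on those in the hypothesis. Constants, logarithms and divisor functions of numbers of size $N^{O(1)}$ are all at most $K$. Only finitely many powers $K^C$ will occur, and we take $\kappa$ so small that each is at most $H^{1/10}$.

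\section{Outline and organization of the paper}
\label{sec:outline}

The two triples in a solution of~\eqref{eq:system} differ by a rational rotation about the axis $\one = (1,1,1)$. For a fixed rotation of height about $H$, the solutions form a linear pattern in three parameters, which is controlled by a $U^3$ norm along arithmetic progressions. We average over a large family of rotations.

This averaging has two effects. First, the moduli of the progressions vary with the rotation, so that the large sieve converts information along progressions into global information. Thus a function which contributes to the count has many derivatives $\Delta_h f$ with a large Fourier coefficient, at some frequency $\phi(h)$. Secondly, $\phi$ satisfies a functional equation whose coefficients vary with the rotation. This rules out bracket expressions such as $\alpha\{\beta h\}$ and forces $\phi$ to be linear. We set up the count in Section~\ref{sec:setup}, prove the sieve estimates in Section~\ref{sec:sieve}, derive the functional equation in Section~\ref{sec:equation} and solve it in Section~\ref{sec:lin}.

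To obtain positivity we use rotations of the form $\rho_1 \rho_2^{-1}$. If both $\rho_1$ and $\rho_2$ preserved the integer lattice, the count would be the mean square of an average over $\rho$. They do not, but a quadratic phase which contributes to the count is a rotation-invariant function times a major arc phase, and such a function can be evaluated at the rotated points. This is done in Section~\ref{sec:phases}, and Section~\ref{sec:pieces} extends the positivity to all bounded functions. We begin, in Section~\ref{sec:deduction}, by deducing the results of the introduction from this last statement.

\section{From positivity to solutions}
\label{sec:deduction}

Let $\Omega = \{ x \in \Z^3 : \sigma \mid \lambda \cdot x \}$, and for $F : \Z^3 \to \C$ with finite support write $\fm(F) = N^{-3} \sum_{x \in \Omega} F(x)$.

\begin{proposition}
\label{prop:positivity}
There are an absolute constant $c_1 > 0$ and a constant $c_0 = c_0(\lambda) > 0$ such that the following holds for large $N$. There is a weight $0 \leq \omega(x,y) \ll (\log N)^2$, supported on the non-trivial solutions to~\eqref{eq:system} in $[N]$, such that
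\begin{align*}
N^{-3} \sum_{x,y} \omega(x,y) F(x) \ol{F(y)} \geq c_0 |\fm(F)|^2 - N^{-c_1}
\end{align*}
whenever $F = f_1 \otimes f_2 \otimes f_3$ with $f_i : [N] \to \C$ and $|f_i| \leq 1$.
\end{proposition}

\textit{Proof of Theorem~\ref{thm:main}.}
Taking $C$ large, we may assume that $N$ is large. Let $A'$ be the intersection of $A$ with a residue class modulo $\sigma$, chosen so that $|A'| \geq \delta N/\sigma$. Then $(A')^3 \subset \Omega$, so $\fm(1_{A'}^{\otimes 3}) \geq (\delta/\sigma)^3$. Proposition~\ref{prop:positivity} gives the theorem with $c = c_1/6$.
\qed

\smallskip

\textit{Proof of Corollary~\ref{cor:main}.}
For (1), in the $i$-th group set the variables with a positive coefficient equal to $x_i$ and the others equal to $y_i$. This gives a system of the form~\eqref{eq:system}.

For (2), take $\lambda = \one$. The solutions to~\eqref{eq:system} in $[N]$ fall into $O(N^2 \log N)$ translation classes, since each class has $N$ members in $[2N]$. By Theorem~\ref{thm:main}, some class has $\gg \delta^6 N (\log N)^{-3}$ non-trivial members in $A$. We can therefore find two of them, $(x,y)$ and $(x + h\one, y + h\one)$, with no entry in common. Then $a = (x, y + h\one)$ and $b = (y, x + h\one)$ satisfy the three equations.
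\qed

\section{Analytic preparation}
\label{sec:setup}

We use a form of the classical parametrization of~\eqref{eq:system} by products in a quadratic ring. Put
\begin{align*}
Q(x) = \sum_{i} \lambda_i x_i^2, \qquad
\Pi = \{ w \in \Z^3 : \lambda \cdot w = 0 \}, \qquad
n = \lambda_1\lambda_2\lambda_3\sigma,
\end{align*}
so that $\Omega = \Z\one \oplus \Pi$. The map
\begin{align*}
Jw = \big( \lambda_2\lambda_3(w_2 - w_3),\ \lambda_3\lambda_1(w_3 - w_1),\ \lambda_1\lambda_2(w_1 - w_2) \big)
\end{align*}
preserves $\Pi$, is skew-symmetric for $Q$, and satisfies $J^2 = -n$ on $\Pi$. From now on $s$ denotes an integer variable. We let $z = p + s\sqrt{-n} \in \Z[\sqrt{-n}]$ act on $\Pi$ as $p + sJ$. Then $Q(zw) = |z|^2 Q(w)$, and $z\Pi$ has index $|z|^2 = p^2 + ns^2$ in $\Pi$ when $z \neq 0$.

For $v = (\mu,w) \in \Z \times \Pi$, the triples
\begin{align}
\label{eq:param}
x = \mu\one + zw, \qquad y = \mu\one + \bar{z}w
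\end{align}
solve~\eqref{eq:system}, since $\lambda \cdot x = \sigma\mu$ and $Q(x) = \sigma\mu^2 + |z|^2 Q(w)$. We denote the six entries $x_1,x_2,x_3,y_1,y_2,y_3$ by $L_1 v,\dots,L_6 v$; these linear forms depend on $z$. For $z$ in $\cZ = \{ z : H/2 < |z| \leq H \}$, we define the counting operator
\begin{align*}
T_z(f_1,\dots,f_6) = \frac{|z|^2}{N^3} \sum_{v \in \Z \times \Pi} \prod_{i=1}^6 f_i(L_i v).
\end{align*}
If either triple lies in $[-CN,CN]^3$, then $v$ lies in a box
\begin{align*}
\cB = \{ (\mu,w) : |\mu| \leq CN,\ |w| \leq CN/H \}
\end{align*}
of cardinality $\asymp N^3/H^2$, and all six entries are $O(N)$. In particular $T_z \ll 1$ for bounded functions. Replacing $z$ by $\bar{z}$ exchanges the two triples.

We need some directions along which two of the forms are constant. Let $u_j \in \Pi$ have $j$-th coordinate $\lambda_j - \sigma$ and other coordinates $\lambda_j$, and put
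\begin{align*}
v_j = (-\lambda_j |z|^2, \bar{z} u_j), \qquad
v_j' = (-\lambda_j |z|^2, z u_j), \qquad
m_{ij}(z) = (z^2 u_j)_i - \lambda_j |z|^2.
\end{align*}
Adding $v_j$ to $v$ changes $x_j$ by $-\sigma|z|^2$, fixes the other two $x_i$, and changes each $y_i$ by $m_{ij}(\bar{z})$. Adding $v_j'$ changes $y_j$ by $-\sigma|z|^2$, fixes the other two $y_i$, and changes each $x_i$ by $m_{ij}(z)$. Since $(u_j)_i \neq 0$, the binary quadratic form $m_{ij}$ is not a multiple of the irreducible form $|z|^2$. Taking the resultant, we get $\gcd(|z|^2, m_{ij}(z)) \ll \gcd(p,s)^3$, and likewise for $m_{ij}(\bar z)$.

Call $z \in \cZ$ \emph{typical} if $\gcd(p,s) \leq K^{10}$ and all the numbers $|m_{ij}(z)|$ and $|m_{ij}(\bar{z})|$ are at least $K^{-10}H^2$. All but a proportion $O(K^{-5})$ of $\cZ$ is typical. We also put
\begin{align*}
D(z) = \sigma |z|^2 \prod_{i,j} |m_{ij}(z) m_{ij}(\bar{z})| \ll H^{38}.
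\end{align*}

\begin{lemma}
\label{lem:gcd}
Let $1 \leq G \leq H$. The proportion of pairs $(z,z') \in \cZ^2$ which are both typical and satisfy $\gcd(D(z),D(z')) > G$ is at most $K G^{-1/60}$.
\end{lemma}

\begin{proof}
Fix $z'$. If the gcd exceeds $G$, then it has a divisor which is either a prime greater than $G^{1/2}$ or an integer in $[G^{1/2},G]$. Hence one of the nineteen quadratic factors of $D(z)$ is divisible by some $d \mid D(z')$, where $d \gg G^{1/38}$ and $d$ is prime or at most $G$. After a unimodular change of variables, the factor has a non-zero coefficient of $p^2$. For fixed $s$ it then has $O(d^{2/3})$ roots $p$ modulo $d$, and $O(1)$ roots if $d$ is prime. So the proportion of $z$ is $O(d^{-1/3} + H^{-1})$. We conclude by summing over $d$ with the divisor bound.
\end{proof}

The next three sections are devoted to the following result.

\begin{theorem}[Inverse theorem]
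\label{thm:inverse}
Let $f_1,\dots,f_6$ be bounded functions such that $\E_{z \in \cZ} |T_z(f_1,\dots,f_6)| \geq K^{-2}$. Then $\|f_i\|_u \ga 1$ for every $i$.
\end{theorem}

\section{Large sieve estimates}
\label{sec:sieve}

For $D \geq 1$ we define
\begin{align*}
\|g\|_{[D]} = \frac{1}{N} \sup_{\eta \in \T} \Big( \sum_{a \bmod D} |\wh{g}(\eta + a/D)|^2 \Big)^{1/2}.
\end{align*}
This measures the correlation of $g$ with a linear phase times a function of period $D$. It can only increase when $D$ is replaced by a multiple. We first show that it controls $T_z$ once one of the functions is a linear phase.

\begin{proposition}
\label{prop:control}
Let $z$ be typical and let $i,j \in \{1,2,3\}$. Suppose that $f_i$ is supported in $[-CN,CN]$, that the other five functions are bounded, and that $f_{3+j}$ is a linear phase restricted to an interval. Then
\begin{align*}
T_z(f_1,\dots,f_6) \la \|f_i\|_{[D(z)]}.
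\end{align*}
The same holds with the two triples exchanged.
\end{proposition}

\begin{proof}
The indicator of the interval is a superposition of linear phases of total mass $O(\log N)$. We may therefore assume that $f_{3+j}$ is a linear phase on all of $\Z$. The summand is still supported in $\cB$.

We split the sum into cosets $\{ v + t v_i + t' v_j' : t,t' \in \Z \}$. A coset which meets $\cB$ has at least $U^2$ points in a box larger by a constant factor, so there are $O(|\cB|/U^2)$ such cosets. It suffices to show that each contributes $\la U^2 \|g\|_{[D(z)]}$, where $g = f_i$.

On a coset, the two entries $x_k$ with $k \neq i$ depend only on $t'$, and the two entries $y_k$ with $k \neq j$ depend only on $t$. They move in steps of size $\ga H^2$. The linear phase factors into a function of $t$ and a function of $t'$. The sum over the coset thus has the form
\begin{align*}
\sum_{t,t'} g(x_0 + mt + m't') b(t) b'(t')
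= \int_\T \wh{g}(\xi) e(-\xi x_0)\, \wh{b}(-m\xi)\, \wh{b'}(-m'\xi) \, d\xi,
\end{align*}
where $m = -\sigma|z|^2$, $m' = m_{ij}(z)$, and the functions $b,b'$ have modulus at most $1$ and $\la U$ non-zero values.

Replace $\xi$ by $\xi + a/m + a'/m'$ and average over $a \bmod m$ and $a' \bmod m'$. The factor $\wh{b}$ does not depend on $a$, and $\wh{b'}$ does not depend on $a'$. By Cauchy--Schwarz in $(a,a')$ and then in $\xi$, the sum is at most
\begin{align*}
\sup_\xi \big( \E_{a,a'} |\wh{g}(\xi + a/m + a'/m')|^2 \big)^{1/2} \|b\|_{\ell^2} \|b'\|_{\ell^2}
\la \ell^{-1/2} N U \|g\|_{[\ell]},
\end{align*}
where $\ell = \operatorname{lcm}(m,m')$. As $z$ is typical we have $\ell \ga H^4$, and $\ell$ divides $D(z)$.
\end{proof}

A function cannot have such periodic structure for many nearly coprime moduli unless it has a large Fourier coefficient.

\begin{proposition}
\label{prop:sieve}
Let $g$ be supported in $[-CN,CN]$, with $\sum |g|^2 \ll N$. Suppose that $\|g\|_{[D(z)D(z')]} \ga 1$ for a dense set of pairs of typical $z,z' \in \cZ$. Then $\|\wh{g}\|_\infty \ga N$. In particular, this holds if $\|g\|_{[D(z)]} \ga 1$ for a dense set of typical $z$.
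\end{proposition}

\begin{proof}
Let $\rho \ga 1$ be a lower bound for both the norm and the density, and pick $R = \lceil C\rho^{-2} \rceil$ pairs at random from the dense set. By Lemma~\ref{lem:gcd}, with positive probability the corresponding moduli $D_1,\dots,D_R$ have all pairwise gcds at most some $G \la 1$. Choose $\eta_r$ attaining the supremum in $\|g\|_{[D_r]}$, and consider all the points $\eta_r + a/D_r$.

For $r \neq r'$, the differences between points of index $r$ and of index $r'$ run through a coset of $\operatorname{lcm}(D_r,D_{r'})^{-1}\Z/\Z$, each value occurring at most $G$ times. Since $D_r D_{r'} \leq N/3$, at most one of these values is within $1/N$ of zero. After discarding at most $R^2 G$ points we are thus left with a $1/N$-separated set. The large sieve inequality~\cite{montgomery} bounds the sum of $|\wh{g}|^2$ over that set by $O(N^2)$. Hence
\begin{align*}
R\rho^2 N^2 \leq O(N^2) + R^2 G \|\wh{g}\|_\infty^2,
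\end{align*}
and the result follows when $C$ is large enough.
\end{proof}

\section{From non-uniformity to a functional equation}
\label{sec:equation}

We first show that the averaged count is controlled by the $U^3$ norm.

\begin{proposition}
\label{prop:u3}
Let $f_1,\dots,f_6$ be bounded, and suppose that $|T_z(f_1,\dots,f_6)| \ga 1$ for a dense set of typical $z$. Then $\|\wh{\Delta_h f_1}\|_\infty \ga N$ for a dense set of $h \in [-CN,CN]$.
\end{proposition}

\begin{proof}
Write $f = f_1$ and $m = m_{11}(z)$. The factors $f_5$ and $f_6$ are constant on lines in the direction $v_1'$, and $O(|\cB|/U)$ such lines meet $\cB$. By Cauchy--Schwarz,
\begin{align*}
|T_z(f_1,\dots,f_6)|^2 \ll \E_{|t| \leq CU} |T_z(\Delta_{mt} f, g_2, g_3, g_4, 1_I, 1_I)|,
\end{align*}
where $g_2,g_3,g_4$ are derivatives of $f_2,f_3,f_4$, and the interval $I = [-CN,CN]$ is large enough for the last two factors to be harmless. Proposition~\ref{prop:control} shows that $\|\Delta_{mt} f\|_{[D(z)]} \ga 1$ for a dense set $S$ of pairs $(z,t)$ with $z$ typical.

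For bounded $g$ and $D \leq N$, Parseval's identity gives
\begin{align*}
\sum_{a \bmod D} |\wh{g}(\eta + a/D)|^2
\ll N \sum_{r \bmod D} \Big| \sum_{x \equiv r} g(x) e(\eta x) \Big|.
\end{align*}
So for each $(z,t) \in S$ there is a unimodular function $\psi_{z,t}$, the product of a linear phase and a function of period $D(z)$, such that $\sum_x f(x+mt) \ol{f(x)} \psi_{z,t}(x)$ is real and $\ga N$. We average over $S$ and apply Cauchy--Schwarz in $x$. With $m' = m_{11}(z')$, this gives
\begin{align*}
\E_{(z,t),(z',t') \in S} \Big| \sum_x f(x+mt) \ol{f(x+m't')}\, \psi_{z,t}(x) \ol{\psi_{z',t'}(x)} \Big| \ga N.
\end{align*}
By Parseval and Cauchy--Schwarz, the inner sum is at most $N\|\Delta_h f\|_{[D(z)D(z')]}$, where $h = mt - m't'$.

Lemma~\ref{lem:gcd} lets us discard the pairs $(z,z')$ for which $\gcd(m,m')$ exceeds a suitable power of $K$. For the remaining pairs, each $h$ arises from $\la U/H^2$ of the $\asymp U^2$ choices of $(t,t')$, that is, from a proportion $\la 1/N$ of them. It follows that, for a dense set of $h$, we have $\|\Delta_h f\|_{[D(z)D(z')]} \ga 1$ for a dense set of $(z,z')$. Proposition~\ref{prop:sieve} completes the proof.
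\end{proof}

Fix a prime $M \asymp N$, so large that all the supports and shifts occurring in this section lie in $[-M/10,M/10]$, and let $\T_M = M^{-1}\Z/\Z$. If $g$ is supported in $[-M/2,M/2]$, then discrete Fourier inversion gives
\begin{align}
\label{eq:discrete}
\|\wh{g}\|_\infty \ll (\log N) \max_{\xi \in \T_M} |\wh{g}(\xi)|.
\end{align}
We call $\Phi : \Z \to \T$ a \emph{quasimorphism} if $\Phi(a+b) - \Phi(a) - \Phi(b)$ takes $\la 1$ values as $a,b$ range over $\Z$.

\begin{lemma}
\label{lem:quasi}
Let $f$ be bounded, let $E \subset [-CN,CN]$ be dense, and suppose that $\phi : E \to \T_M$ satisfies $|\wh{\Delta_h f}(\phi(h))| \ga N$ on $E$. Then there are a dense subset $E'$ of $E$ and a quasimorphism $\Phi$ such that $\phi - \Phi$ takes $\la 1$ values on $E'$.
\end{lemma}

\begin{proof}
We work in $\Z/M\Z$. By~\cite[Proposition~6.1]{gowers:sz}, the graph of $\phi$ contains $\ga M^3$ additive quadruples. The Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality~\cite{TV} then provide a dense set $E'$ such that the graph $\Gamma$ of $\phi$ over $E'$ satisfies $|4\Gamma - 3\Gamma| \la M$. If $X$ is a vertical fibre of $3\Gamma - 3\Gamma$, then $|X| |\Gamma| \leq |4\Gamma - 3\Gamma|$ because $\Gamma$ is a graph, and so $|X| \la 1$. The same holds for the fibres of $2\Gamma - \Gamma$.

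By Ruzsa's covering lemma, there is a set $R$ with $|R| \la 1$ such that every $h \in \Z/M\Z$ can be written as $a - b + r$, with $a,b \in E'$ and $r \in R$. Fix one such representation for each $h$, and put $\Phi(h) = \phi(a) - \phi(b)$. Then $\Phi(h+h') - \Phi(h) - \Phi(h')$ lies in a fibre of $3\Gamma - 3\Gamma$ above a point of $R + R - R$. For $h \in E'$, the difference $\phi(h) - \Phi(h)$ lies in a fibre of $2\Gamma - \Gamma$ above a point of $R$. Finally we lift $\Phi$ to $\Z$.
\end{proof}

Now let $f_1,\dots,f_6$ be as in Theorem~\ref{thm:inverse}. For typical $z$, choose $\eps_z$ of modulus one such that $\eps_z T_z(f_1,\dots,f_6) \geq 0$, and put $\eps_z = 0$ otherwise. We introduce the dual function
\begin{align}
\label{eq:dual}
\cD(x) = \E_{z \in \cZ}\, \eps_z \frac{|z|^2}{N^2} \sum_{v :\, L_1 v = x} F_z(v),
\qquad
F_z(v) = \prod_{i=2}^6 f_i(L_i v).
\end{align}
It is a constant multiple of a bounded function, and $\sum f_1 \cD \ga N$.

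\begin{proposition}[Functional equation]
\label{prop:equation}
There are a dense set $E \subset [-CN,CN]$, a map $\phi : E \to \T$, quasimorphisms $\Phi_1,\dots,\Phi_6$ and constants $\chi_1,\dots,\chi_6 \in \T$ with the following properties.
\begin{enumerate}
\item On $E$ we have $|\wh{\Delta_h \cD}(\phi(h))| \ga N$, and $\phi - \Phi_1$ takes $\la 1$ values.
\item For a dense set of $(z,k) \in \cZ \times \cB$, and for all $u \in \Pi$,
\begin{align}
\label{eq:functional}
\Big\| \sum_{i=1}^6 L_i(0,u) \big( \Phi_i(L_i k) + \chi_i \big) \Big\| \la |u| \frac{H}{N}.
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
By Cauchy--Schwarz,
\begin{align*}
\E_z\, \eps_z T_z(\ol{\cD},f_2,\dots,f_6) = N^{-1} \sum |\cD|^2 \ga 1.
\end{align*}
Proposition~\ref{prop:u3}, the bound~\eqref{eq:discrete} and Lemma~\ref{lem:quasi} now give $E$, $\phi$ and $\Phi_1$ satisfying (1).

We first move the derivative inside the dual function, following~\cite{PP}. For suitable $c_h$, of modulus one on $E$ and zero elsewhere, we have
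\begin{align*}
N^{-2} \sum_h c_h \sum_x \cD(x+h) \ol{\cD(x)} e(\phi(h) x) \ga 1.
\end{align*}
Expand $\cD(x+h)$ by~\eqref{eq:dual}. Then substitute $h = h_0 + L_1 k$ and $v \mapsto v + k$, and average over $k \in \cB$. The left-hand side becomes
\begin{align*}
\E_z\, \eps_z \frac{|z|^2}{N^4} \sum_{h_0,v} \ol{\cD(L_1 v - h_0)}\;
\E_k\, c_{h_0 + L_1 k} F_z(v+k)\, e\big( \phi(h_0 + L_1 k)(L_1 v - h_0) \big),
\end{align*}
where $h_0 \ll N$ and $v$ ranges over $O(|\cB|)$ values. We apply Cauchy--Schwarz in $(z,h_0,v)$, which duplicates $k$ to a pair $k,k'$. We rename $k - k'$ as $k$, enlarging $\cB$ accordingly, and fix the value $h'$ of $h_0 + L_1 k'$ by the pigeonhole principle. Put $\phi_1(h) = \phi(h' + h) - \phi(h')$ for $h \in E - h'$, so that $\phi_1 - \Phi_1$ takes $\la 1$ values. We obtain a dense set $S$ of pairs $(z,k)$, with $z$ typical and $L_1 k \in E - h'$, on which
\begin{align}
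\label{eq:differenced}
\big| T_z\big( 1_I\, e(\phi_1(L_1 k)\, \cdot\,), \Delta_{L_2 k} f_2, \dots, \Delta_{L_6 k} f_6 \big) \big| \ga 1.
\end{align}
Here $I = [-M/2,M/2]$, and inserting $1_I$ does not change the sum.

Next we replace the $i$-th function in~\eqref{eq:differenced} by a linear phase on $I$, for $i = 4,5,6,2,3$ in this order. At each step, some function in the opposite triple is already of that form. For each $h$, expand $g_h = \Delta_h f_i$ in a discrete Fourier series on $I$. Write $g_h = g_h^\sharp + g_h^\flat$, where $g_h^\sharp$ collects the frequencies $\xi \in \T_M$ with $|\wh{g_h}(\xi)| \geq \tau N$. There are $O(\tau^{-2})$ of these, with coefficients $O(1)$. Moreover $\sum |g_h^\flat|^2 \ll N$, and $\|\wh{g_h^\flat}\|_\infty \ll \tau N \log N$ by~\eqref{eq:discrete}.

By Proposition~\ref{prop:control}, the contribution of $g_h^\flat$ to~\eqref{eq:differenced} is $\la \|g_h^\flat\|_{[D(z)]}$, where $h = L_i k$. For each $z$, the value $L_i k$ is $O(N)$, and it equals any given $h$ for a proportion $O(1/N)$ of the $k$. Take $\tau = K^{-C}$ with $C$ large, and apply Proposition~\ref{prop:sieve} for each $h$. It follows that $g_h^\flat$ accounts for less than half of~\eqref{eq:differenced} on at least half of $S$. For these pairs, one of the $O(\tau^{-2})$ terms of $g_h^\sharp$ contributes $\ga 1$.

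Choosing one term at random for each $h$, we find a map $\phi_i$ with $|\wh{g_h}(-\phi_i(h))| \ga N$ such that~\eqref{eq:differenced} persists on a dense set when the $i$-th function is replaced by $1_I\, e(\phi_i(L_i k)\, \cdot\,)$. A dense set of values $h$ occur as $L_i k$ for $\ga |\cZ||\cB|/N$ of the surviving pairs. We apply Lemma~\ref{lem:quasi} to $-\phi_i$ on this set. After shrinking $S$ once more, we have a quasimorphism $\Phi_i$ such that $\phi_i(L_i k) - \Phi_i(L_i k)$ takes $\la 1$ values on $S$.

After the five steps, \eqref{eq:differenced} says that the linear exponential sum $\sum_v e(\sum_i \phi_i(L_i k) L_i v)$, taken over a convex region inside a box $\cB$, has modulus $\ga |\cB|$. Let $u$ belong to a fixed basis of $\Pi$. The region is covered by $O(|\cB| H/N)$ lines in the direction $(0,u)$, and the sum along each is a geometric series. Hence $\| \sum_i L_i(0,u) \phi_i(L_i k) \| \la H/N$. This extends to all $u$ by linearity, and we conclude by pigeonholing the values $\chi_i$ of $\phi_i - \Phi_i$.
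\end{proof}

\section{Linearization of the frequencies}
\label{sec:lin}

A function with values in $\T$ is \emph{tame} on a set if its values there can be covered by $\la 1$ arcs of length $1/N$. A quasimorphism $\Phi$ is \emph{linear} on an interval if $\Phi(a) - \theta a$ is tame on that interval for some $\theta \in \R$. We use the following facts repeatedly, for $X \geq H$ and $1 \leq q \la 1$.
\begin{enumerate}
\item[(a)] A quasimorphism which is tame on a dense subset $S$ of $[-X,X]$ is tame on $[-X,X]$. Indeed, Ruzsa's covering lemma gives $[-X,X] \subset S - S + R$ with $|R| \la 1$.
\item[(b)] If $q\Phi$ or $a \mapsto \Phi(qa)$ is linear on $[-X,X]$, then so is $\Phi$. The first case is immediate, and the second follows from (a), applied to the multiples of $q$.
\end{enumerate}

The next lemma is where the variation of the coefficients in~\eqref{eq:functional} is used.

\begin{lemma}
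\label{lem:short}
Let $Y,Z$ be quasimorphisms and let $Y',Z' : \Z \to \T$ be arbitrary. Suppose that
\begin{align}
\label{eq:short}
\| pZ(p) + sY(p) + pY'(s) + Z'(s) \| \la H/N
\end{align}
for a dense set of $(p,s) \in [-2H,2H]^2$. Then $Y$ and $Z$ are linear on $[-H,H]$.
\end{lemma}

\begin{proof}
Suppose first that $Z = 0$; in this case we allow $s$ to range over $[-4H,4H]$. By Cauchy--Schwarz, there is a dense set of pairs $(s,s')$ for which~\eqref{eq:short} holds at both $(p,s)$ and $(p,s')$ for all $p$ in some dense set $P$. We choose such a pair with $|s| \ga H$ and $g = \gcd(s,s') \la 1$. Fix $p_0 \in P$, and write $y_r = Y(p_0 + r) - Y(p_0)$ for $r \in P - p_0$. Then
\begin{align*}
\| s y_r + r Y'(s) \| \la H/N, \qquad \| s' y_r + r Y'(s') \| \la H/N.
\end{align*}
By B\'ezout's identity, $g y_r = r\alpha + \eta_r$ for some $\alpha \in \T$ and real numbers $\eta_r \la H^2/N$. Substituting this in the first estimate, we get $\| s\eta_r + r\alpha' \| \la H/N$ for some $\alpha'$. Therefore
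\begin{align*}
\| s(r'\eta_r - r\eta_{r'}) \| \la H^2/N
\end{align*}
for all $r,r' \in P - p_0$. The real number inside is $\la H^4/N$, hence less than $1/2$ in absolute value, so its absolute value obeys the same bound. Fixing $r'$ with $|r'| \ga H$, we get $\eta_r - r\eta_{r'}/r' \la 1/N$. Thus $gY$ differs from a linear function by a function which is tame on $P$, and $Y$ is linear by (a) and (b).

In the general case, subtract~\eqref{eq:short} at $(p,s_0)$ from~\eqref{eq:short} at $(p,s)$, for a suitable fixed $s_0$. This eliminates $Z$, so $Y$ is linear by the first case, with $s - s_0$ in place of $s$.

Now fix $s$ such that~\eqref{eq:short} holds for a dense set of $p$. By the pigeonhole principle, $Y(p)$ is within $1/N$ of a fixed affine function on a dense subset $P$ of this set. So there are $\beta,\gamma \in \T$ with $\| p(Z(p) + \beta) + \gamma \| \la H/N$ on $P$. For a dense set of $(p,d)$, both $p$ and $p+d$ lie in $P$, and $Z(p+d) = Z(p) + Z(d) + \chi$ for a fixed $\chi$. Subtracting the estimates at $p+d$ and at $p$ gives
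\begin{align*}
\| dZ(p) + p(Z(d) + \chi) + d(Z(d) + \chi + \beta) \| \la H/N.
\end{align*}
The first case applies again, and shows that $Z$ is linear.
\end{proof}

We now pass from short progressions to the whole interval.

\begin{lemma}
\label{lem:long}
Let $\Phi$ be a quasimorphism. Suppose that $p \mapsto \Phi(pt)$ is linear on $[-H,H]$ for a dense set of $t \in [-CN/H,CN/H]$. Then $\Phi$ is linear on $[-CN,CN]$.
\end{lemma}

\begin{proof}
Let $S$ be the dense set, let $K_1$ be a large power of $K$, and put $d_0 = \lfloor N/(HK_1) \rfloor$. For $1 \leq d \leq d_0$, the translates $S + ad$ with $0 \leq a \leq K_1$ lie in an interval of length $O(N/H)$, so they cannot be disjoint. Hence $ad \in S - S$ for some $1 \leq a \leq K_1$, and $p \mapsto \Phi(pad)$ is linear on $[-H,H]$. By (b), the map $p \mapsto \Phi(pd)$ is linear on $[-H,H]$ for \emph{every} $1 \leq d \leq d_0$.

Define $d_{j+1} = \lceil d_j H^{-1/2} \rceil$. This sequence reaches $1$ after a number of steps bounded by an absolute constant. We show by downward induction that $\Phi$ is linear on $[-Hd_j,Hd_j]$; the case $d_j = 1$ has just been proved.

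Put $X = Hd_{j+1}$, $d = d_j$ and $B = X/d$, so that $H^{1/2} \leq B \leq H$. Suppose that $\Phi(h) - \theta h$ is tame for $|h| \leq X$, and choose $\alpha$ such that $\Phi(pd) - \alpha p$ is tame for $|p| \leq H$. Then $p \mapsto \zeta p$ is tame for $|p| \leq B$, where $\zeta = \alpha - \theta d$. By the pigeonhole principle, $\zeta = a/q + \eta$ with $1 \leq q \la 1$ and $|q\eta| \leq 1/N$. As $p$ runs over the multiples of $q$ up to $B$, the point $\zeta p$ traverses an arc of length $\asymp B|\eta|$ in steps of at most $1/N$. Tameness thus forces $B\eta \la 1/N$.

Put $\theta' = \theta + \eta/d$. Then $\Phi(h) - \theta' h$ is tame on $[-X,X]$, since $X\eta/d \la 1/N$. It is tame on $\{ pd : |p| \leq H \}$, since $\alpha p - \theta' pd = ap/q$. It is therefore tame on the sumset of these two sets, which contains $[-Hd,Hd]$. This completes the induction. As $Hd_0 \ga N$, the lemma follows from (a).
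\end{proof}

\textit{Proof of Theorem~\ref{thm:inverse}.}
We start from Proposition~\ref{prop:equation}, and we use the vectors $w = (\lambda_3,0,-\lambda_1)$ and $w' = (\lambda_2,-\lambda_1,0)$ of $\Pi$. By Cauchy--Schwarz on lines in the direction $(0,w)$, there is a dense set of $(z,k,t)$, with $|t| \leq CN/H$, such that~\eqref{eq:functional} holds at both $k$ and $k + t(0,w)$. We subtract the two relations. For $u \in \Pi$ and $i \leq 3$ we have
\begin{align*}
L_i(0,u) = pu_i + s(Ju)_i, \qquad L_{3+i}(0,u) = pu_i - s(Ju)_i.
\end{align*}
After pigeonholing the defects of the quasimorphisms, the increment of $\Phi_i(L_i k)$ is therefore $\Phi_i(ptw_i)$ plus a function of $(s,t)$. Likewise the increment of $\Phi_{3+i}(L_{3+i}k)$ is $\Phi_{3+i}(ptw_i)$ plus a function of $(s,t)$. So for a dense set of $t$, and for both $u = w'$ and $u = Jw'$, the hypothesis of Lemma~\ref{lem:short} holds with
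\begin{align*}
Z_u(p) = \sum_{i=1}^3 u_i (\Phi_i + \Phi_{3+i})(ptw_i), \qquad
Y_u(p) = \sum_{i=1}^3 (Ju)_i (\Phi_i - \Phi_{3+i})(ptw_i).
\end{align*}
These functions are thus linear on $[-H,H]$. Since $J^2 w' = -nw'$ and $w_2 = w_3' = 0$,
\begin{align*}
nZ_{w'}(p) - Y_{Jw'}(p) = 2n\lambda_2 \Phi_1(\lambda_3 pt) + \text{constant}.
\end{align*}
By (b) and Lemma~\ref{lem:long}, $\Phi_1$ is linear on $[-CN,CN]$.

It follows that $\phi(h) - \theta h$ is tame on $E$ for some $\theta$. We cover its values by $\la 1$ arcs of length $K^{-C}/N$, with $C$ large, and pigeonhole. This gives $\beta$ such that $|\wh{\Delta_h \cD}(\theta h + \beta)| \ga N$ for a dense set of $h$. With $g(x) = \cD(x) e(\theta x^2/2)$, we obtain
\begin{align*}
N^3 \la \sum_h |\wh{\Delta_h g}(\beta)|^2
= \int_\T |\wh{g}(\xi)|^2 |\wh{g}(\xi + \beta)|^2 \, d\xi
\ll N \|\wh{g}\|_\infty^2.
\end{align*}
Hence $\|\cD\|_u \ga 1$.

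By~\eqref{eq:dual}, there is a quadratic phase $\psi(x) = e(\lambda_1\theta' x^2 + \beta' x)$ such that $|T_z(1_I\psi,f_2,\dots,f_6)| \ga 1$ for a dense set of typical $z$. We use the second equation of~\eqref{eq:system} to transfer the factor $e(\lambda_1\theta' x_1^2)$ to the other five functions. The first function is then a linear phase on an interval. Propositions~\ref{prop:control} and~\ref{prop:sieve} show that $f_{3+j}(x) e(\lambda_j\theta' x^2)$ has a Fourier coefficient $\ga N$, for $j = 1,2,3$. This proves the theorem for $f_4,f_5,f_6$, and exchanging the triples proves it for $f_1,f_2,f_3$.
\qed

\section{Positivity for quadratic phases}
\label{sec:phases}

We now define the weight of Proposition~\ref{prop:positivity}. Let $\cP$ be the set of $z \in \Z[\sqrt{-n}]$ such that $|z|^2$ is a prime in $(H/2,H]$. The Chebotarev density theorem, applied to the ring class field of $\Z[\sqrt{-n}]$ (see~\cite[\S9]{cox}), gives $|\cP| \gg H/\log H$. For $z_1,z_2$ independent and uniform in $\cP$, the product $z = z_1\bar{z}_2$ lies in $\cZ$, and takes each value with probability $O((\log N)^2/H^2)$. For a non-trivial solution $(x,y)$ in $[N]$, we put
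\begin{align*}
\omega(x,y) = \E_{z_1,z_2 \in \cP}\, |z|^2\, 1\big[ (x,y) \text{ is of the form~\eqref{eq:param} with } z = z_1\bar{z}_2 \big],
\end{align*}
and we put $\omega = 0$ elsewhere. The condition forces $|z|^2$ to divide the non-zero integer $Q(x - \mu\one)$, where $\mu = \lambda \cdot x/\sigma$. This integer has $O(1)$ prime factors greater than $H/2$, so $\omega \ll (\log N)^2$. Exchanging $z_1$ and $z_2$ shows that $\omega$ is symmetric, so the form
\begin{align*}
\cT(F,F') = N^{-3} \sum_{x,y} \omega(x,y) F(x) \ol{F'(y)}
\end{align*}
is Hermitian.

Unless $z$ lies on one of $O(1)$ lines, the six forms $L_i$ are distinct, and the trivial solutions make up a proportion $O(H/N)$ of $\cB$. So for $F = f_1 \otimes f_2 \otimes f_3$ and $F' = f_1' \otimes f_2' \otimes f_3'$, with bounded factors supported in $[N]$,
\begin{align}
\label{eq:compare}
\cT(F,F') = \E_{z_1,z_2}\, T_{z_1\bar{z}_2}\big(f_1,f_2,f_3,\ol{f_1'},\ol{f_2'},\ol{f_3'}\big) + O(H^{-1/2}).
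\end{align}
In particular,
\begin{align}
\label{eq:transfer}
|\cT(F,F')| \geq \frac{1}{2K}
\quad \Longrightarrow \quad
\E_{z \in \cZ} \big| T_z\big(f_1,f_2,f_3,\ol{f_1'},\ol{f_2'},\ol{f_3'}\big) \big| \geq K^{-2}.
\end{align}

A tensor product of three quadratic phases on $[N]$ can be written as
\begin{align}
\label{eq:phase}
\begin{split}
F(x) &= 1_{[N]^3}(x)\, e\big( \theta Q(x) + \beta \lambda \cdot x + P(x) \big), \\
P(x) &= \alpha_2 x_2^2 + \alpha_3 x_3^2 + \beta_2 x_2 + \beta_3 x_3.
\end{split}
\end{align}
We fix one such representation for each $F$, and use primes for the parameters of a second function $F'$. We say that $P$, or a pair $(\theta,\beta)$, is \emph{$R$-major} if there is an integer $1 \leq q \leq R$ such that $\|q\alpha\| \leq R/N^2$ for each quadratic parameter $\alpha$, and $\|q\alpha\| \leq R/N$ for each linear one.

We need Weyl's inequality in several variables, which is the abelian case of~\cite[Theorem~8.6]{GT:orbits}, as corrected in the erratum. Let $\Psi$ be a real polynomial of bounded degree in a bounded number of variables. Let $I_j \subset [-N_j,N_j]$ be intervals of length $\ga N_j$, where $N_j \geq H$. If the average of $e(\Psi)$ over $\prod_j I_j$ has modulus $\ga 1$, then there is $1 \leq q \la 1$ such that $\|q\alpha\| \la \prod_j N_j^{-i_j}$ for the coefficient $\alpha$ of each non-constant monomial $\prod_j t_j^{i_j}$.

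\begin{lemma}
\label{lem:major}
There is $R \la 1$ such that the following holds for all $F,F'$ of the form~\eqref{eq:phase}.
\begin{enumerate}
\item If $|\cT(F,F')| \geq 1/K$, then $P$, $P'$ and $(\theta - \theta', \beta - \beta')$ are $R$-major.
\item If $|\fm(F)| \geq 1/K$, then $P$ and $(\theta,\beta)$ are $R$-major.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2), detect the condition $x \in \Omega$ with characters modulo $\sigma$, and apply Weyl's inequality in each coordinate.

For (1), put
\begin{align*}
a = (\theta - \theta')\lambda + (0,\alpha_2,\alpha_3), \qquad a' = (0,\alpha_2',\alpha_3'),
\end{align*}
and define $b,b'$ in the same way from the linear parameters. The phase of $F(x)\ol{F'(y)}$ on~\eqref{eq:param} is the polynomial
\begin{align*}
\Psi(z,v) = \sum_{i=1}^3 \big( a_i x_i^2 + b_i x_i - a_i' y_i^2 - b_i' y_i \big)
\end{align*}
in $p$, $s$, $\mu$ and two coordinates of $w$. Cut the ranges of these five variables into intervals of relative length $K^{-C}$. The cutoffs $1 \leq x_i, y_i \leq N$ are constant on all but a proportion $O(K^{-C})$ of the resulting boxes. By~\eqref{eq:transfer}, $\E_z |\E_v\, e(\Psi(z,v))| \ga 1$ on one of the boxes. We apply Cauchy--Schwarz in $z$, and then Weyl's inequality to $\Psi(z,v) - \Psi(z,\tilde{v})$.

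The terms of $\Psi$ which involve $a,a'$ and are divisible by $\mu$ are
\begin{align*}
\mu^2\, \one \cdot (a - a') + 2\mu p\, (a - a') \cdot w + 2\mu s\, (a + a') \cdot Jw.
\end{align*}
So for some $q \la 1$, the five coefficients of this expression, multiplied by $q$, are within $\la N^{-2}$ of integers. They are integer linear forms in the five parameters $\theta - \theta', \alpha_2, \alpha_3, \alpha_2', \alpha_3'$, and we claim that these forms are linearly independent. Indeed, if they all vanish, then $a - a'$ and $a + a'$ are orthogonal to $\Pi$, so $a$ and $a'$ are multiples of $\lambda$. Then $a' = 0$ because its first coordinate vanishes, and $a = 0$ because $\one \cdot a = 0$. A fixed multiple of each parameter is therefore an integer combination of the five coefficients. The linear parameters are treated in the same way, using the terms $\mu\, \one \cdot (b - b') + p\, (b - b') \cdot w + s\, (b + b') \cdot Jw$.
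\end{proof}

\begin{proposition}
\label{prop:gram}
To each $F$ of the form~\eqref{eq:phase} one can attach a function $V_F : \Omega \to \C$, with $|V_F| \leq 1$ and support in $\{ Q \leq \sigma N^2 \}$, in such a way that
\begin{align}
\label{eq:gram}
\cT(F,F') = \fm(V_F \ol{V_{F'}}) + O(1/K), \qquad \fm(F) = \fm(V_F) + O(1/K).
\end{align}
\end{proposition}

\begin{proof}
For $z \in \cP$, define the rotation
\begin{align*}
\rho_z(\mu\one + w) = \mu\one + |z|^{-2} z^2 w.
\end{align*}
It acts on $\R^3$, preserving volume. It also acts bijectively on $\Omega/q\Omega$ for each $q \leq H/2$, since $|z|^2$ is then invertible modulo $q$. Both actions preserve $Q(x)$ and $\lambda \cdot x$.

Let $R$ be as in Lemma~\ref{lem:major}. If $P$ is not $R$-major we put $V_F = 0$, and then~\eqref{eq:gram} follows from that lemma; the same applies to $F'$. Otherwise we split each coefficient of $P$ into a rational with denominator $q \leq R$ and a small remainder. On $\Omega$ this gives a factorization $1_{[N]^3}\, e(P) = g\gamma$. Here $g$ is a unimodular function on $\Omega/q\Omega$. The function $\gamma$ is defined on $\R^3$, and is the indicator of $[1,N]^3$ times a phase with Lipschitz constant $O(R/N)$ on that cube. We set
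\begin{align*}
V_F(x) = e(\theta Q(x) + \beta\lambda \cdot x)\, \E_{z \in \cP}\, g(\rho_z x) \gamma(\rho_z x),
\end{align*}
where $\rho_z$ acts modulo $q$ inside $g$, and on $\R^3$ inside $\gamma$.

For $z_1,z_2 \in \cP$, write $\rho_j = \rho_{z_j}$ and
\begin{align*}
W(x) = e\big( (\theta - \theta')Q(x) + (\beta - \beta')\lambda \cdot x \big)\,
g(\rho_1 x)\gamma(\rho_1 x)\, \ol{g'(\rho_2 x)\gamma'(\rho_2 x)}.
\end{align*}
By definition, $\fm(V_F\ol{V_{F'}}) = \E_{z_1,z_2} N^{-3} \sum_{x \in \Omega} W(x)$. On the other hand, let $\Omega' = \Z\one \oplus \bar{z}_1\bar{z}_2\Pi$, which has index $|z_1z_2|^2$ in $\Omega$. For $x = \mu\one + \bar{z}_1\bar{z}_2 w \in \Omega'$, the points $\rho_1 x$ and $\rho_2 x$ are exactly the two triples~\eqref{eq:param} with $z = z_1\bar{z}_2$. Hence~\eqref{eq:compare} gives
\begin{align*}
\cT(F,F') = \E_{z_1,z_2}\, \frac{[\Omega:\Omega']}{N^3} \sum_{x \in \Omega'} W(x) + O(H^{-1/2}).
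\end{align*}
Let $R' = (KR)^C$ with $C$ large. We distinguish two cases.

Suppose first that $(\theta - \theta', \beta - \beta')$ is $R'$-major. Then $W$ is the product of a function on $\Omega/q''\Omega$ with $q'' \la 1$, the indicator of a convex set of diameter $O(N)$, and a function with Lipschitz constant $\la 1/N$ on that set. The index $[\Omega:\Omega'] \leq H^2$ is coprime to $q''$, so $\Omega'$ surjects onto $\Omega/q''\Omega$. By Riemann summation, the normalized sums of $W$ over $\Omega$ and over $\Omega'$ are both within $\la H^2/N$ of the same quantity. This quantity is the mean of the periodic factor times the normalized integral of the other factors.

Suppose next that $(\theta - \theta', \beta - \beta')$ is not $R'$-major. Then $|\cT(F,F')| < 1/K$ by Lemma~\ref{lem:major}. To bound the sum over $\Omega$, write $x = \mu\one + w$ and fix $w$. The values of $\mu$ in the support of $W$ split into $O(KR^3)$ progressions of common difference at most $R^2$, on each of which the last four factors of $W$ are constant up to $O(1/K)$. The remaining phase is $\sigma(\theta - \theta')\mu^2 + \sigma(\beta - \beta')\mu$ plus a constant. If $C$ is large enough, Weyl's inequality bounds its sum over each progression by $N/(K^2R^3)$. Thus $\fm(V_F\ol{V_{F'}}) \ll 1/K$, and the first estimate in~\eqref{eq:gram} is proved.

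The second estimate is similar. If $(\theta,\beta)$ is not $R'$-major, both sides are $O(1/K)$ by the argument just given. If it is, then $e(\theta Q + \beta\lambda \cdot x)$ factors as $g_0\gamma_0$, with $g_0$ periodic and $\gamma_0$ slowly varying, and both factors are invariant under each $\rho_z$. By Riemann summation, the contribution of $z$ to $\fm(V_F)$ is, up to an error $\la 1/N$, the mean of $(g_0g) \circ \rho_z$ times the normalized integral of $(\gamma_0\gamma) \circ \rho_z$. Neither factor changes when $\rho_z$ is replaced by the identity, and this replacement gives $\fm(F)$.
\end{proof}

\section{Assembling the argument}
\label{sec:pieces}

\textit{Proof of Proposition~\ref{prop:positivity}.}
Choose $c_0 > 0$ such that $\{ x \in \Omega : Q(x) \leq \sigma N^2 \}$ has at most $N^3/c_0$ elements, and consider the Hermitian form
\begin{align*}
\cT_0(F,F') = \cT(F,F') - c_0\, \fm(F) \ol{\fm(F')}.
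\end{align*}
Let $\cA$ be the absolutely convex hull of the quadratic phases $e(\theta x^2 + \beta x)$, viewed as functions on $[N]$. We prove by induction on $j \in \{0,1,2,3\}$ that there is an absolute constant $\eps_j > 0$ such that, for large $N$,
\begin{align}
\label{eq:induction}
\cT_0(F,F) \geq -N^{-\eps_j}
\end{align}
whenever $F = f_1 \otimes f_2 \otimes f_3$, where $f_i : [N] \to \C$ is bounded for $i \leq j$ and $f_i \in \cA$ for $i > j$. The case $j = 3$ is the proposition.

For $j = 0$, we have $F = \sum_k a_k F_k$ with $\sum_k |a_k| \leq 1$ and each $F_k$ of the form~\eqref{eq:phase}. Put $V = \sum_k a_k V_{F_k}$. Proposition~\ref{prop:gram} and Cauchy--Schwarz give
\begin{align*}
\cT_0(F,F) = \fm(|V|^2) - c_0 |\fm(V)|^2 + O(1/K) \geq -O(1/K).
\end{align*}

Let $j \geq 1$, and fix the two functions $f_i$ with $i \neq j$. Write $F_f$ for the tensor product with $f$ in position $j$. Then
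\begin{align*}
\cT_0(F_f,F_g) = \langle \cK f, g \rangle = \E_{a,b \in [N]}\, \cK(b,a) f(a) \ol{g(b)}
\end{align*}
for a Hermitian kernel $\cK$. All inner products and $L^p$ norms below refer to the uniform probability measure on $[N]$. We need two properties of $\cK$.

First, $|\cK| \leq N^{o(1)}$. The rank-one part of $\cT_0$ contributes $O(1)$. For the rest, consider a non-trivial solution~\eqref{eq:param} with $x_j = a$ and $y_j = b$. Then $a - b = 2s(Jw)_j$ is non-zero, which leaves $N^{o(1)}$ choices for $s$. There are then $O(H)$ choices for $p$ and $O(N/H)$ choices for $w$, and $\mu$ is determined. Each such $(z,v)$ contributes $O((\log N)^2/N)$ to $\cK(b,a)$.

Secondly, there is an absolute constant $C_1$ such that $|\langle \cK f, g \rangle| \leq 1/K$ for all bounded $f,g$ with $\|g\|_u \leq K^{-C_1}$. For the form $\cT$, this follows from~\eqref{eq:transfer} and Theorem~\ref{thm:inverse}. For the rank-one part, it follows from the bound $|\fm(F_g)| \leq \|g\|_u$.

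Put $\eta = K^{-1/6}$, and suppose that $\langle \cK f, f \rangle \leq -\eta$ for some bounded $f$. Then $\cK$ has an eigenfunction $\psi$ with $\|\psi\|_2 = 1$ and eigenvalue at most $-\eta$. The first property gives $\|\psi\|_\infty \leq \eta^{-2}$. The second, applied to $\eta^2\psi$, then gives
\begin{align*}
|\langle \psi, g \rangle| \leq \eta^{-3}/K = \eta^3
\qquad \text{whenever} \quad \max\big( \|g\|_\infty, K^{C_1}\|g\|_u \big) \leq 1.
\end{align*}
The unit ball of the norm dual to $\|\cdot\|_u$ is $\cA$. By the Hahn--Banach theorem, we can therefore write $\psi = K^{C_1}\varphi + \psi'$ with $\varphi \in \cA$ and $\|\psi'\|_1 \leq \eta^3$. Since $|\cK| \leq \eta^{-1}$ and $\|\psi\|_1 \leq 1$, it follows that
\begin{align*}
K^{2C_1} \cT_0(F_\varphi,F_\varphi) \leq \langle \cK\psi, \psi \rangle + 3\eta^2 \leq -\eta/2.
\end{align*}
If $\kappa$ is small enough in terms of $\eps_{j-1}$ and $C_1$, this contradicts~\eqref{eq:induction} for $j-1$. Hence~\eqref{eq:induction} holds for $j$ with $\eps_j = \kappa/6$.
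\qed

\section{Final remarks}
\label{sec:remarks}

Our argument does not settle the true density bound for~\eqref{eq:general} with arbitrary coefficients. A power saving for the system implies one for its linear equation. This is unknown for every linear equation in which no proper non-empty set of coefficients has sum zero, so a new idea would be needed already in the linear setting. The case where the coefficients split into two groups with sum zero, but not three, may be more accessible. However, the symmetry between the two triples used in Section~\ref{sec:phases} is then missing.

Finally, when $s > 6$, the solutions given by Corollary~\ref{cor:main}(1) are non-trivial in the sense of Ruzsa~\cite{ruzsa}, but they have repeated entries. We expect that a power saving also holds for solutions in distinct integers under the same hypothesis, but we have not proved this.

\end{document}
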